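# Almost all right-angled Coxeter groups are quasi-isometrically rigid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for almost every finite graph $\Gamma$, every self-quasi-isometry of the right-angled Coxeter group $W_\Gamma$ is at bounded distance from a left multiplication. This determines all finitely generated groups quasi-isometric to $W_\Gamma$, and classifies almost all right-angled Coxeter groups up to quasi-isometry. We deduce it from a finite condition on $\Gamma$ that implies quasi-isometric rigidity of the building of every graph product of finite groups over $\Gamma$.

## 1. Introduction

Let $\Gamma$ be a finite simplicial graph with vertex set $V$, and let $G$ be a graph product over $\Gamma$ of nontrivial finite groups $G_v$. Let $X$ be the Cayley graph of $G$ with respect to $\bigcup_v G_v\setminus\{1\}$. It is the chamber graph of a right-angled building. If every $G_v$ has order two, then $G=W_\Gamma$ and $X$ is the 1-skeleton of the Davis complex. We write $\mathrm{QI}(G)$ for the group of self-quasi-isometries of $G$ modulo bounded distance.

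**Theorem A.** *There is a constant $C$ with the following property. Fix $\varepsilon>0$, and let $\Gamma$ be the Erdős–Rényi random graph on $n$ vertices with edge probability $p$, where*
$$C\sqrt{\frac{\log n}{n}}\le p\le 1-(1+\varepsilon)\frac{\log n}{n}.$$
*With probability tending to one:*

1. *the natural map $W_\Gamma\to \mathrm{QI}(W_\Gamma)$ is an isomorphism;*
2. *a finitely generated group is quasi-isometric to $W_\Gamma$ if and only if it has a homomorphism to $W_\Gamma$ with finite kernel and finite-index image.*

The upper bound on $p$ is sharp (Remark 7.4). The lower bound is within a factor $O(\sqrt{\log n})$ of the threshold $n^{-1/2}$ for relative hyperbolicity [BCF1]. We make no claim for smaller $p$.

Theorem A follows from a deterministic result. For $S\subseteq V$, let $S^\perp$ be the set of vertices adjacent to every vertex of $S$. Call $S$ *irreducible* if $|S|\ge2$ and the subgraph induced on $S$ is not a join. A *non-edge* is a pair $e$ of distinct non-adjacent vertices, which we call *non-neighbours*. Put $\hat e=e\cup e^\perp$. Two non-edges $e,f$ are *orthogonal* if $f\subseteq e^\perp$, that is, if they are the diagonals of an induced square.

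A nonempty family $\mathcal A$ of non-edges is *saturated* if every $e\in\mathcal A$ has a *witness*: a vertex $c\notin\hat e$ such that $\mathcal A$ contains every non-edge $f\subseteq e^\perp$ with $f\not\subseteq \mathrm{lk}(c)$.

**Definition.** A non-complete graph is *tight* if it satisfies the following conditions.

- **(T1)** For every non-edge $e$, the set $e^\perp$ is irreducible, $|e^\perp|\ge3$, and $e^{\perp\perp}=e$.
- **(T2)** For distinct vertices $v,w$, there is a non-edge $e$ with $v\in\hat e$ and $w\notin\hat e$.
- **(T3)** Any two saturated families have members that are equal or orthogonal.

The random graphs of Theorem A are tight with probability tending to one. Large Paley graphs and the triangle-free Higman–Sims graph are explicit examples (Section 7).

**Theorem B.** *Let $G,G'$ be graph products of finite groups over tight graphs $\Gamma,\Gamma'$. Every quasi-isometry $X\to X'$ is at finite distance from a unique graph isomorphism. The distance is bounded in terms of $G$, $G'$ and the quasi-isometry constants. Moreover:*

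1. *$G$ and $G'$ are quasi-isometric if and only if there is an isomorphism $\Gamma\to\Gamma'$ preserving the orders of the vertex groups;*
2. *$\mathrm{QI}(G)=\mathrm{Aut}(X)$, and every finitely generated group quasi-isometric to $G$ acts properly and cocompactly on $X$;*
3. *$\mathrm{QI}(W_\Gamma)=W_\Gamma\rtimes\mathrm{Aut}(\Gamma)$.*

Taking $p=1/2$ shows that the right-angled Coxeter groups on $n$ generators form $(1+o(1))\,2^{\binom n2}/n!$ quasi-isometry classes. This is asymptotically the number of their isomorphism classes.

The geometric input holds for all graphs. Let $\mathrm{ess}(S)$ be the set of vertices of $S$ having a non-neighbour in $S$, and put $S^*=\mathrm{ess}(S^\perp)$. Write $G_S=\langle G_v:v\in S\rangle$. Call $S$ *thin* if it is a non-edge whose two vertex groups have order two. A *dual pair* is a pair of irreducible sets $A,B$, not both thin, with $A^*=B$ and $B^*=A$.

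**Theorem C.** *Let $G,G'$ be arbitrary graph products of finite groups over finite graphs, and let $(A,B)$ be a dual pair for $G$. A quasi-isometry $G\to G'$ sends each coset of $G_{A\cup B}$ within uniformly bounded Hausdorff distance of a coset of $G'_{A'\cup B'}$, for some dual pair $(A',B')$.*

### Previous results

Genevois [G2] proved that quasi-isometries of graph products of finite groups preserve the subgroups defined by minsquare subgraphs. He posed the problem of classifying the groups whose whole graph is minsquare. Tight graphs are minsquare, since (T3) forces the orthogonality graph on non-edges to be connected. Theorem B therefore solves that problem for almost all graphs. It also solves Problem 22 of Farb–Hruska–Thomas [FHT] for these buildings.

Rigidity of quasi-isometries was known for Fuchsian buildings, by Bourdon–Pajot [BP] and Xie [X]. Bounds–Xie [BX] deduced it for right-angled Coxeter groups over thick generalized polygons. For other classification results see [DT] and the survey [Da]. Mu [Mu] recently asked whether rigidity holds for a broad class of right-angled Coxeter groups. To our knowledge, no earlier quasi-isometric rigidity or classification theorem for these groups covers a positive proportion of graphs.

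For random right-angled Coxeter groups, earlier results concern such properties as thickness, divergence and relative hyperbolicity [BHS, BFHS, BCF1], and uniqueness of the cubical coarse median [BCF2]. Huang [H2], extending Bestvina–Kleiner–Sageev [BKS], classified right-angled Artin groups with finite outer automorphism group. Those groups have many quasi-isometries far from isometries.

The methods of [H1, BBP] start from top-dimensional flats. In a random graph these need not involve most generators, so we work with two-dimensional flats in every dimension. Several ideas are borrowed:

- Morse surfaces are modelled on the Morse quasiflats of Huang–Kleiner–Stadler [HKS].
- Lemma 4.2 adapts Bowditch's top-rank argument [Bo2]. The use of branching to straighten lines has top-rank counterparts in [Bo2, BBP].
- The passage from cones to coarse geometry is in the style of Kapovich–Leeb [KL].
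- Recovering a vertex from the product regions through it follows the strategy of [H2].

## 2. Preliminaries

Call $S\subseteq V$ *essential* if $S=\mathrm{ess}(S)$. An essential set is the join of its irreducible components. The operation $*$ reverses inclusions. For essential $S$ we have $S\subseteq S^{**}$, and hence $S^{***}=S^*$. The subgroup $G_{\mathrm{ess}(S)}$ has finite index in $G_S$.

### The graph $X$

We use the following standard facts; see [G1] and [G2, §2].

The graph $X$ is quasi-median. Its maximal cliques are the *panels* $gG_v$. The hyperplane containing $gG_v$ has *label* $v$ and carrier $gG_{\mathrm{st}(v)}$, and it cuts $X$ into *sectors*. The distance between two vertices is the number of hyperplanes separating them.

Cosets $gG_S$ are gated, and the hyperplanes crossing them have labels in $S$. Finitely many pairwise intersecting gated sets have a common vertex (the Helly property). A closest pair of vertices in two gated sets is separated exactly by the hyperplanes separating the sets.

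Write $\pi$ for gate projections. Given cosets $gG_S$ and $hG_T$, choose $g,h$ so that $k=g^{-1}h$ is shortest. Then
$$\pi_{gG_S}(hG_T)=gG_U,\qquad U=S\cap T\cap\mathrm{supp}(k)^\perp. \tag{1}$$
Indeed, for $u\in G_T$, the gate of $ku$ in $G_S$ is its maximal prefix in $G_S$. This prefix consists of syllables of $u$ that can be shuffled past $k$.

Let $\Sigma$ be the graph whose vertices are the cosets $gG_C$, with $C$ a possibly empty clique. An edge labelled $v$ joins $gG_C$ to $gG_{C\cup\{v\}}$ when $v\in C^\perp$. This is the 1-skeleton of a finite-dimensional CAT(0) cube complex [Dv], in which crossing hyperplanes have adjacent labels. With edges of length $1/2$, it contains $G$ isometrically and coarsely densely. If a path with labels in $S$ starts at a coset containing $g$, it ends at a coset meeting $gG_S$.

### Asymptotic cones

Let $M$ be an asymptotic cone of $X$, or equivalently of $\Sigma$. Limits and the phrase "almost all $n$" refer to its ultrafilter. The space $M$ is a complete geodesic median metric space, and is bi-Lipschitz to a CAT(0) space. Write $m$ for its median and $[x,y]$ for the set of points metrically between $x$ and $y$. Convexity refers to these intervals. Products carry the $\ell^1$ metric.

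A *segment* is a nondegenerate compact geodesic. A *rectangle* is an isometrically embedded product of two segments. A *quadrangle* is a tuple $(x,y,z,w)$ with $y,w\in[x,z]$ and $x,z\in[y,w]$. Any three corners of a quadrangle determine the fourth.

We use these facts about median spaces [Bo1, Bo3].

**(M1)** A closed convex set $C$ has a 1-Lipschitz gate projection $\pi_C$, which preserves convexity. If a convex set $C'$ meets $C$, then $\pi_C(C')=C\cap C'$.

**(M2)** Suppose closed convex sets $C,C'$ project onto each other; we call them *parallel*. Then the two projections are inverse isometries, and $(u,v,\pi_{C'}v,\pi_{C'}u)$ is a quadrangle for all $u,v\in C$.

**(M3)** Every finite subset of $M$ lies in an isometrically embedded finite CAT(0) cube complex $K$, whose cubes are metrized as $\ell^1$ boxes.

For (M3), see [Bo1, §6]. One starts from the finite median subalgebra generated by the set, repeatedly bisects its parallel classes of edges, and takes the closure. We subdivide $K$ freely, and call its 2-cells squares.

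## 3. Residues in the cone

A *residue* is a nonempty limit $R=\lim g_nG_S\subseteq M$, where we may take $S$ essential. Residues are closed and convex. Their gate projections are limits of gate projections in $X$.

**Lemma 3.1.** *Let $R=\lim g_nG_S$ and $Q=\lim h_nG_T$, with $S,T$ essential.*

*(a) There is $U\subseteq S\cap T$ such that $\pi_R(Q)$ and $\pi_Q(R)$ are limits of $G_U$-cosets contained in $g_nG_S$ and $h_nG_T$ respectively.*

*(b) If $\pi_R(Q)$ is coarsely dense in $R$, or has nonempty interior in $R$, then $U=S$.*

*(c) If $R,Q$ are at finite Hausdorff distance, then $S=T$ and $g_nG_{S\cup S^\perp}=h_nG_{S\cup S^\perp}$ for almost all $n$.*

*Proof.* Part (a) is the limit of (1). For (b), suppose $v\in S\setminus U$. Choose a non-neighbour $w\in S$ of $v$, and nontrivial $a\in G_v$, $b\in G_w$. For any $g$, the element $g(ab)^j\in gG_S$ is at distance $2j$ from $g$ and at distance at least $j$ from $gG_U$. In the limit, this contradicts either hypothesis.

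In (c), part (b) gives $U=S=T$. The connecting elements in (1) therefore lie in $G_{S^\perp}$. ∎

So a residue $R$ has a well-defined *type* $t(R)=S$. Nonempty intersections of two residues are residues. If $R\subseteq Q$, then $t(R)\subseteq t(Q)$, with equality only if $R=Q$. Consequently every nonempty $Y\subseteq M$ lies in a smallest residue $R(Y)$, and we put $t(Y)=t(R(Y))$. Residues of empty type are points. Residues of thin type are lines.

By (c), the residue
$$P(R)=\lim g_nG_{S\cup S^\perp}=R\times R^\perp$$
depends only on $R$. The fibres $\{x\}\times R^\perp$ are residues of type $S^*$, which we call *transverse fibres*. The residues at finite Hausdorff distance from $R$ are exactly the fibres $R\times\{y\}$.

**Lemma 3.2.** *If $(x,y,z,w)$ is a quadrangle and $R=R(\{x,y\})$, then $w$ lies in the transverse fibre of $P(R)$ through $x$. Consequently, a rectangle $I\times J$ is the product, inside $P(R(I))$, of its side $I$ with a segment in $R(I)^\perp$. In particular $t(J)\subseteq t(I)^*$.*

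*Proof.* Represent the corners by vertices $x_n,y_n,z_n,w_n$ of $\Sigma$. Project $y_n,w_n$ to $[x_n,z_n]$, and then project $x_n,z_n$ to the new interval $[y_n,w_n]$. This produces quadrangles in $\Sigma$ with the same limit.

Every hyperplane separating $x_n$ from $y_n$ now crosses every hyperplane separating $x_n$ from $w_n$. Hence there are $S$ and $T\subseteq S^\perp$ with
$$x=\lim g_n,\qquad y=\lim g_ns_n,\qquad w=\lim g_nt_n,\qquad s_n\in G_S,\ t_n\in G_T.$$
By Lemma 3.1(a), we can write $R=\lim h_nG_{t(R)}$ with $t(R)\subseteq S$, $h_n\in g_nG_S$ and $\lim h_n=x$. Since $g_n^{-1}h_n$ commutes with $t_n$, we get $w=\lim h_nt_n$. This proves the first assertion. The second follows because three corners of a quadrangle determine the fourth. ∎

A segment, ray or line is *regular* if it is convex and all its subsegments have the same type. Every convex segment contains a regular one: take a subsegment of minimal type. The type of a convex segment is irreducible, since a convex segment in a product lies in a fibre.

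**Lemma 3.3.** *Let $R$ be a residue of irreducible type $S$, and let $y\in R$. There is a family of at least two rays from $y$ in $R$, any two of which form a regular line of type $S$. If $S$ is not thin, the family can be taken infinite.*

*Proof.* Consider eventually periodic infinite words of nontrivial syllables with labels in $S$, such that consecutive labels are non-neighbours and the period uses all of $S$. There are at least two such words, and infinitely many unless $S$ is thin.

Each word traces a ray in $\Sigma$ in which no two consecutive edges span a square. Such a ray is convex. Two of these rays form a geodesic line once their common initial segment is removed. Translate the rays by $g_n$, where $y=\lim g_n$, and pass to the limit. We obtain convex rays in $R$ whose pairwise unions are geodesics. Each label of $S$ occurs with positive density, so every subsegment has type $S$.

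It remains to check convexity of a union of two rays. Take $a,a'$ on different rays and $z\in[a,a']$. The points $b=m(y,a,z)$ and $b'=m(y,a',z)$ lie on the rays, and $(y,b,z,b')$ is a quadrangle. Since $S\not\subseteq S^*$, Lemma 3.2 forces $b=y$ or $b'=y$. Thus $z\in\{b,b'\}$. ∎

## 4. Morse surfaces

A *Morse surface* is a subspace $D\subseteq M$ that is a 2-manifold without boundary and has the following property: for each closed disc in $D$ and each interior point $p$ of that disc, the boundary circle is not null-homotopic in $M\setminus\{p\}$.

Open subsets of Morse surfaces are Morse. Homeomorphisms between cones preserve Morse surfaces. A rectangle is *Morse* if its interior is. By invariance of domain, every rectangle contained in a Morse surface is Morse.

**Lemma 4.1.** *Let $I\times J$ be a rectangle.*

*(a) If it is Morse, then $I,J$ are convex and $(t(I)\cup t(J))^*=\emptyset$.*

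*(b) If $I,J$ are regular and $(t(I)\cup t(J))^*=\emptyset$, then it is Morse.*

*(c) If it is Morse, and $S\supseteq t(I)$, $T\supseteq t(J)$ are essential sets with $T\subseteq S^\perp$, then $S$ and $T$ are irreducible.*

*Proof.* (a) If $I$ is not convex, some geodesic $I'\subseteq R(I)$ with the same endpoints misses an interior point $s$ of $I$. The residue $R(I)$ is contractible, being a retract of $M$. So $\partial(I\times J)$ can be homotoped to $\partial(I'\times J)$ by moving two sides within $R(I)\times\partial J$, and then filled by $I'\times J$. This null-homotopy misses $(s,u)$ for interior $u\in J$, a contradiction.

The product $Q=R(I)\times R(J)$ is a residue of type $t(I)\cup t(J)$. If $Q^\perp$ were not a point, we could push the interior of the rectangle off itself inside $P(Q)$. This proves the second assertion.

(b) The rectangle is convex by Lemma 3.2. Let $\pi$ be its gate projection. We claim:

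> If $u=\pi(z)$ and $u'=\pi(z')$ differ in both coordinates, then $u\in[z,z']$.

Put $c=m(z,z',u)$ and $c'=m(z,z',u')$. Consider a wall of $M$, that is, a partition into two convex sets. If it cuts the rectangle, it separates neither $u$ from $c$ nor $u'$ from $c'$. Otherwise it separates neither $u$ from $u'$ nor $c$ from $c'$. Walls detect betweenness, so $(u,u',c',c)$ is a quadrangle. By regularity, $t(\{u,u'\})\supseteq t(I)\cup t(J)$. The transverse fibre in Lemma 3.2 is therefore a point. So $c=u$, proving the claim.

Now take coordinates on the rectangle centred at an interior point $p$, and write $\pi(z)=(z_1,z_2)$. Define $\kappa:M\setminus\{p\}\to\mathbb R/\mathbb Z$ by
$$\kappa(z)=\begin{cases}z_1/(z_1+z_2)&\text{if }z_1,z_2>0,\\ 0&\text{otherwise.}\end{cases}$$
This is continuous at points with $\pi(z)\neq p$. If $\pi(z)=p\ne z$, the claim shows that $\kappa$ vanishes on the open ball of radius $d(z,p)$ about $z$. So $\kappa$ is continuous. It has degree $\pm1$ on each simple closed curve around $p$ in the rectangle.

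(c) The set $t(I)$ is irreducible, so it lies in one component of $S$. Any other component would lie in $(t(I)\cup t(J))^*$. The same argument applies to $T$. ∎

**Lemma 4.2.** *Let $D_1,\dots,D_r$ be Morse surfaces, and let $C_i\subseteq D_i$ be compact. There is a complex $K$ as in (M3) such that, for each $i$, some neighbourhood of $C_i$ in $D_i$ is a union of squares of $K$.*

*Proof.* Cover the $C_i$ by the interiors of finitely many closed discs $\Delta$, each lying in the interior of a larger closed disc $\Delta'$ of the same surface. Choose $K$ to contain a sufficiently fine finite subset of each $\partial\Delta'$.

Joining successive points by geodesics in $K$ gives a loop uniformly close to $\partial\Delta'$. The CAT(0) geodesic homotopy between these loops misses $\Delta$. Since $K$ is contractible, the Morse property gives $\Delta\subseteq K$. Thus $K$ contains a relatively compact open neighbourhood $O_i$ of $C_i$ in $D_i$.

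Subdivide $K$ so that its cubes are much smaller than the distance from $C_i$ to $\overline{O_i}\setminus O_i$. An interior point of a cube of dimension at least three has a simply connected punctured neighbourhood in $K$. It therefore cannot lie in $O_i$. Hence $O_i\subseteq K^{(2)}$.

Suppose an open square meets $O_i$ near $C_i$. The intersection is open in the square by invariance of domain, and closed in it by the choice of subdivision. So $O_i$ contains the square and its closure. Finally, $O_i\cap K^{(1)}$ is nowhere dense in $O_i$, so these closed squares cover a neighbourhood of $C_i$. ∎

A *seam* of a Morse surface $D$ at $p$ is the germ of an arc starting at $p$ and contained in $D\cap D'$, where $D'$ is a Morse surface and $D\cap D'$ has empty interior in $D$. Homeomorphisms between cones preserve seams.

**Lemma 4.3.** *Let $p$ be an interior point of a rectangle $I\times J$ contained in a Morse surface $D$.*

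*(a) Every seam at $p$ is one of the four axis directions. If one is parallel to $I$, then $t(I')^*$ is not thin for some subsegment $I'\subseteq I$.*

*(b) If $I,J$ are regular and $t(I)^*$ is not thin, then both directions parallel to $I$ are seams at $p$.*

*Proof.* (a) Apply Lemma 4.2 to $D,D'$ at $p$, and subdivide finely so that $p$ is a vertex. The two surfaces share no square. So the seam runs along a short edge $E\subseteq I\times J$, which is a side of a square in $D'$. By Lemma 4.1(a), $E$ is convex, and hence parallel to an axis.

Suppose $E$ is parallel to $I$ and $t(E)^*$ is thin. By Lemma 3.2, both this square and $E\times J$ lie in the strip $E\times R(E)^\perp\cong E\times\mathbb R$. Since $E\times J$ extends to both sides of $E$, they overlap in an open set. This is a contradiction.

(b) Move $I$ and $J$ to their parallels through $p$. Then $J$ lies in the transverse fibre of $P(R(I))$ through $p$, whose type $t(I)^*$ is irreducible by Lemma 4.1(c). Take four rays at $p$ in this fibre, as in Lemma 3.3. By convexity, at least two of them meet $J$ only at $p$.

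These two rays contain a regular segment $J'$ of type $t(I)^*$ with $p$ in its interior. By Lemma 4.1(b), $I\times J'$ is Morse. It meets $I\times J$ exactly in $I$. Take $D'$ to be a small neighbourhood of $p$ in $I\times J'$. ∎

## 5. Proof of Theorem C

A *dual product* is a residue $R_A\times R_B$ of type $A\cup B$, where $(A,B)$ is a dual pair. Its *fibres* are the sets $R_A\times y$ and $x\times R_B$.

**Proposition 5.1.** *Let $\theta:M\to M'$ be a bi-Lipschitz homeomorphism between asymptotic cones of graph products of finite groups. Then $\theta$ maps each dual product onto a dual product, and maps its fibres onto fibres.*

*Proof.* Let $P=R_A\times R_B$ be a dual product, with $B$ not thin. Take any regular lines $\alpha\subseteq R_A$ and $\beta\subseteq R_B$ of types $A$ and $B$. Since $(A\cup B)^*=\emptyset$, the plane $\alpha\times\beta$ is Morse. So is $D=\theta(\alpha\times\beta)$.

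By Lemma 4.3, the seams at each point of $\alpha\times\beta$ are the two $\alpha$-directions if $A$ is thin, and all four axis directions otherwise.

**Step 1. In the interior of any rectangle $I\times J\subseteq D$, the curves $\theta(\alpha\times y)$ are locally straight and parallel to an axis.**

If $A$ is not thin, the four seams at a point map to the four axis directions. A homeomorphism of surfaces preserves their cyclic order up to reversal. So opposite directions map to opposite directions.

If $A$ is thin, then:

> $(\dagger)$ For any subsegments $I'\subseteq I$ and $J'\subseteq J$, at least one of $t(I')^*$ and $t(J')^*$ is thin.

Otherwise, shrink $I',J'$ to regular segments. This can only enlarge the two sets, so Lemma 4.3(b) gives a point with four seams, which is impossible. By $(\dagger)$ and Lemma 4.3(a), all seams inside $I\times J$ are parallel to the same axis. This proves Step 1.

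**Step 2. Each $\theta(\alpha\times y)$, with $y\in\beta$, is a convex line.**

Take segments $\alpha_0\subseteq\alpha$ and $\beta_0\subseteq\beta$, and apply Lemma 4.2 to $\theta(\alpha_0\times\beta_0)\subseteq D$. Subdivide so that no arc $\theta(\alpha_0\times y)$ lies in one cube. For all but finitely many $y\in\beta_0$, this arc avoids the vertices of $K$.

Each point of such an arc is interior to a rectangle in $D$ consisting of one square, or of two squares sharing an edge. By Step 1, the arc runs straight across a row of squares dual to one hyperplane of $K$. Let $\gamma$ be the edge path along one side of the row, and $J$ an edge across it.

Two consecutive squares form a Morse rectangle. So two consecutive edges of $\gamma$ form a convex segment, and do not span a square. Hence $\gamma$ is a geodesic of $K$, and the whole row is a rectangle
$$\gamma\times J\subseteq D. \tag{2}$$
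By Lemma 4.1(a), $\gamma$ is convex, and therefore so is $\theta(\alpha_0\times y)$.

Intervals depend continuously on their endpoints in the Hausdorff metric. So the exceptional arcs are convex too. Exhausting $\alpha$ and $\beta$ proves Step 2.

**Step 3. The case where $A$ is thin.**

Here $\alpha=R_A$. The rectangle (2) has seams parallel to $\gamma$, so $t(\gamma')^*$ is not thin for some subsegment $\gamma'\subseteq\gamma$. By $(\dagger)$, the set $A'=t(J)^*$ is thin. By Lemma 3.2, every subsegment of $\gamma$ or of its parallels has type $A'$.

Put $B'=A'^*$. This set is not thin, contains $t(J)$, and is irreducible by Lemma 4.1(c). Also
$$A'\subseteq B'^*\subseteq t(J)^*=A'.$$
Thus $(A',B')$ is a dual pair.

Nested segments of thin type have the same smallest residue. So for all but countably many $y\in\beta$, the line $\theta(R_A\times y)$ lies in a residue of such a type $A'$, and hence equals it.

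As $\beta$ varies, these points $y$ are dense in $R_B$, by Lemma 3.3. The image lines are pairwise at finite Hausdorff distance, so they are fibres of one dual product $P'$. By continuity, $\theta$ maps every $R_A\times y$ onto a line fibre of $P'$. The same argument for $\theta^{-1}$ and $P'$ gives $\theta^{-1}(P')\subseteq P$. Thus $\theta(P)=P'$.

In this case the word *fibre* in the conclusion refers only to the line fibres $R_A\times y$. The other fibres may be sheared, as happens in $\mathbb Z\times F_2$, and we never use them.

**Step 4. The case where neither set is thin.**

Steps 1 and 2 now apply to both factors. For $x\in R_A$ and $y\in R_B$, put
$$U_x=R(\theta(x\times R_B)),\qquad V_y=R(\theta(R_A\times y)).$$
We claim that
$$U_x\cap V_y=\{\theta(x,y)\}. \tag{3}$$

By Lemma 3.3, choose tripods of rays centred at $x$ and $y$, and let $\alpha,\beta$ be lines in them. Write $\tau$ for the tripod at $x$. By Step 2, each $\theta(\tau\times y')$ is a convex tripod. Any two of these are at finite Hausdorff distance. Their projections to each other are convex and coarsely dense, hence surjective. So they are parallel, and the projections match their centres.

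By Lemma 4.2 and Step 1, there is a small rectangle $I\times J\subseteq\theta(\alpha\times\beta)$ with $I\subseteq\theta(\alpha\times y_1)$ and $J\subseteq\theta(x_1\times\beta)$, for some $x_1,y_1$. Shrinking it, choose $u\in\theta(\alpha\times y_1)$ with $I\subseteq[\theta(x,y_1),u]$.

For every $y'\in R_B$, (M2) gives a quadrangle of the form $(\theta(x,y_1),u,u',\theta(x,y'))$. By Lemma 3.2, all the points $\theta(x,y')$ lie in a single residue of type contained in $t(I)^*$. Thus $t(U_x)\subseteq t(I)^*$. Symmetrically, $t(V_y)\subseteq t(J)^*$. The type of $U_x\cap V_y$ lies in $(t(I)\cup t(J))^*=\emptyset$, which proves (3).

By (3) and (M1), $\pi_{U_x}(\theta(x',y))=\theta(x,y)$. So $\pi_{U_x}(U_{x'})$ is a residue containing $\theta(x\times R_B)$, and must equal $U_x$. The residues $U_x$ are therefore all parallel, and $\theta|_P$ is a product map into $P(U_x)$.

Put $A'=t(U_x)^*$ and $B'=A'^*\supseteq t(U_x)$. Then $B'^*=A'$, and $\theta|_P$ is a product map into a residue $P'$ of type $A'\cup B'$. Both sets are irreducible by Lemma 4.1(c). Neither is thin, because both factors contain tripods.

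Apply the same argument to $\theta^{-1}$. It sends $P'$ by a product map into a dual product $P''\supseteq P$, with types $A''\supseteq A$ and $B''\supseteq B$. Then $A''=B''^*\subseteq B^*=A$, and likewise $B''=B$. So $P''=P$, and the proposition follows. ∎

We record the fibre statement in the precise form just proved:
$$\text{if }(A,B)\text{ is a dual pair and }B\text{ is not thin, then }\theta\text{ maps each }R_A\times y\text{ onto a fibre of }\theta(P). \tag{4}$$

A *block* is a coset of $G_{E\cup E^\perp}$, where $E=A\cup B$ for a dual pair $(A,B)$. Since $E^\perp$ is a clique, it suffices to prove Theorem C for blocks. Dual products are exactly the nonempty limits of blocks. By Lemma 3.1(c), two sequences of blocks with the same nonempty limit agree for almost all $n$. In particular, distinct blocks are at infinite Hausdorff distance.

*Proof of Theorem C.* Fix quasi-isometry constants. Consider all sets $Y=\phi(P)$, where $\phi$ has these constants and $P$ is a block. For $z\in Y$, say that a block $P'$ *$\delta$-fits $Y$ at $(z,r)$* if
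$$Y\cap B(z,r)\subseteq N_{\delta r}(P')\quad\text{and}\quad P'\cap B(z,r)\subseteq N_{\delta r}(Y),$$
where balls and neighbourhoods are closed.

For every $\delta>0$, a $\delta$-fit exists for all sufficiently large $r$, uniformly in $Y$ and $z$. Otherwise, take the cone along counterexamples with $r_n\to\infty$, based at $z_n$ and scaled by $r_n$. By Proposition 5.1, $\lim Y_n$ is a limit of blocks. These blocks fit for almost all $n$, a contradiction.

Next, there is $\delta<1$ such that the following holds for all sufficiently large $r$. If $P'$ and $P''$ are $\delta$-fits at $(z,r)$ and $(z',r')$, with $r\le r'\le2r$ and $d(z,z')\le r/2$, then $P'=P''$. Otherwise, take counterexamples with $\delta_n\to0$ and $r_n\to\infty$. The residues $\lim P'_n$ and $\lim P''_n$ contain the basepoint and agree near it. They are equal by Lemma 3.1(b). So $P'_n=P''_n$ for almost all $n$, again a contradiction.

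The sets $Y$ are uniformly coarsely connected. Hence there is a uniform $r_0$ such that a single block $P'$ fits $Y$ at every $(z,r)$ with $r\ge r_0$. In particular $Y\subseteq N_{r_0}(P')$. If some $w\in P'$ had distance $r\ge r_0$ from $Y$, the fit at a nearest point of $Y$ would give $r\le\delta r$. So the Hausdorff distance between $Y$ and $P'$ is at most $r_0$. ∎

## 6. Proof of Theorem B

Assume that $\Gamma,\Gamma'$ are tight, and let $\phi:X\to X'$ be a quasi-isometry. Theorem C, applied to $\phi$ and a quasi-inverse, gives a bijection $\Phi$ between blocks. The Hausdorff distance between $\phi(P)$ and $\Phi(P)$ is at most a uniform constant $r_0$.

By (T1), each $(e,e^\perp)$ is a dual pair, $e^\perp$ is not thin, and $\hat e^\perp=\emptyset$. We call
$$P_e(x)=xG_{\hat e}$$
a *principal block* with *label* $e$. The block determines its label. Two principal blocks are *orthogonal* if they intersect and their labels are orthogonal.

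**Lemma 6.1.** *The maps $\Phi^{\pm1}$ preserve principal blocks and orthogonality.*

*Proof.* Use cones with constant basepoints, and let $\theta$ be the map induced by $\phi$. For a principal block $P$ with label $e$, let $T_P$ be the limit of any $G_e$-coset in $P$. By (4), $\theta(T_P)$ is a fibre of $\lim\Phi(P)$, of some type $A'$.

Choose a non-edge $e'\subseteq A'$ and a residue $T'\subseteq\theta(T_P)$ of type $e'$. By (T1) for $\Gamma'$ and (4), $\theta^{-1}(T')$ is a residue. It lies in $T_P$ and is not a point, so it has type $e$ and equals $T_P$. Hence $A'=e'$. Thus $\Phi(P)$ is principal and $\theta(T_P)=T_{\Phi(P)}$.

It now suffices to show that distinct principal blocks $P,Q$, with labels $e,f$, are orthogonal exactly when $T_Q\subseteq\lim P$. Orthogonality clearly implies this inclusion.

Conversely, assume the inclusion. Apply (1) to a $G_f$-coset in $Q$ and to $P$. By Lemma 3.1(b), $f\subseteq\hat e$ and the connecting element lies in $G_{f^\perp}$. So $P$ meets $Q$, and either $f=e$ or $f\subseteq e^\perp$. The first alternative would give $P=Q$. ∎

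The next lemma is the only place where (T3) is used.

**Lemma 6.2.** *For each vertex $x\in X$, the blocks $P'_e=\Phi(P_e(x))$, as $e$ ranges over all non-edges, have a common vertex.*

*Proof.* Write $e'$ for the label of $P'_e$. Fix a hyperplane $H$ of $X'$ and one of its sectors. Let $\mathcal A$ be the family of those $e$ for which $P'_e$ lies in that sector. We show that $\mathcal A$ is saturated if it is nonempty.

Fix $e\in\mathcal A$, and let $\mathcal F$ be the set of non-edges $f\subseteq e^\perp$ not in $\mathcal A$. For $f\in\mathcal F$, the block $P'_f$ is orthogonal to $P'_e$. It meets the sector without lying in it, so $H$ crosses it.

*We first construct a principal block $Q'$ that is orthogonal to every $P'_f$ with $f\in\mathcal F$, and is neither equal nor orthogonal to $P'_e$.*

Choose a shortest path from $P'_e$ to the carrier of $H$, starting at a vertex $y$. Let $H_1$ be the first hyperplane it crosses, or $H$ itself if the path is trivial. Then $H_1$ does not cross $P'_e$, but it crosses every $P'_f$ with $f\in\mathcal F$.

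Let $v$ be the label of $H_1$, so that its carrier is $yG'_{\mathrm{st}(v)}$. We have $v\notin\widehat{e'}$ and $v\in\widehat{f'}$ for $f\in\mathcal F$. Since $f'\subseteq e'^\perp$, it follows that $v\in f'^\perp$. Write $e'=\{a,b\}$ with $a$ not adjacent to $v$, and set
$$Q'=P_{\{a,v\}}(y).$$
This block is neither equal nor orthogonal to $P'_e$. Its label is orthogonal to each $f'$, so we only need to show that it meets each $P'_f$.

By the Helly property, $P'_f$ meets $P'_e\cap yG'_{\mathrm{st}(v)}$. A common vertex has the form $ygh$, with $g\in G'_{e'^\perp\cap\mathrm{lk}(v)}$ and $h\in G'_b$. Since $b\in f'^\perp$, we have $yg\in P'_f$. Since $e'^\perp\cap\mathrm{lk}(v)\subseteq\{a,v\}^\perp$, we also have $yg\in Q'$. This completes the construction.

*We now find a witness for $e$.* Put $Q=\Phi^{-1}(Q')$, and let $U\subseteq e^\perp$ be the union of the members of $\mathcal F$. By Lemma 6.1, $Q$ is orthogonal to each $P_f(x)$ with $f\in\mathcal F$. In particular, its label lies in $U^\perp$.

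Suppose that $U^\perp\subseteq\hat e$. Then
$$\bigcap_{f\in\mathcal F}\hat f\subseteq U\cup U^\perp\subseteq\hat e,$$
where an empty intersection is the whole set. By the Helly property, $Q$ meets $\bigcap_{f\in\mathcal F}P_f(x)$, which lies in $P_e(x)$. The label of $Q$ lies in $\hat e$, so $Q$ is equal or orthogonal to $P_e(x)$. This contradicts the choice of $Q'$. Hence there is $c\in U^\perp\setminus\hat e$, and $c$ is a witness for $e$. So $\mathcal A$ is saturated.

If two blocks $P'_e$ were disjoint, they would lie in different sectors of a hyperplane. These sectors would give two saturated families with no equal or orthogonal members, because orthogonal blocks intersect. This contradicts (T3). The Helly property finishes the proof. ∎

*Proof of Theorem B.* Let $\mathcal P(x)$ be the set of principal blocks containing $x$. By (T2), their intersection is $\{x\}$. Lemma 6.2, applied in both directions, gives vertices $x',x''$ with
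$$\Phi(\mathcal P(x))\subseteq\mathcal P(x'),\qquad \Phi^{-1}(\mathcal P(x'))\subseteq\mathcal P(x'').$$
Thus $x''=x$, and both inclusions are equalities. The assignment $\psi(x)=x'$ is therefore a bijection, and $\psi(P)=\Phi(P)$ for every principal block $P$.

A nonempty intersection of principal blocks is a coset of some $G_S$. By (T2), every panel is such an intersection. So the panels are exactly the minimal such intersections with more than one vertex. Hence $\psi^{\pm1}$ preserve panels, and $\psi$ is a graph isomorphism.

The vertex $\phi(x)$ is within $r_0$ of every block in $\mathcal P(\psi(x))$. For each $w\in V'$, (T2) provides one of these blocks that is crossed by no hyperplane labelled $w$. So at most $r_0$ hyperplanes labelled $w$ separate $\phi(x)$ from $\psi(x)$. Therefore
$$d(\phi(x),\psi(x))\le |V'|\,r_0.$$

Now consider any isomorphism $X\to X'$. Its action on the panels at a vertex $x$ gives a bijection $\sigma_x:V\to V'$ preserving the orders of the vertex groups. This bijection is a graph isomorphism, since edges in distinct panels at $x$ span a square exactly when their labels are adjacent.

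If $y\in xG_v$, then $\sigma_x$ and $\sigma_y$ agree on $\mathrm{st}(v)$, because opposite edges of a square have the same label. For $w\notin\mathrm{st}(v)$, the automorphism $\sigma_y^{-1}\sigma_x$ fixes $\{v,w\}^\perp$ pointwise. It therefore preserves $\{v,w\}^{\perp\perp}=\{v,w\}$, and fixes $w$. So $\sigma_x$ is independent of $x$.

Every isomorphism thus maps principal blocks onto principal blocks. Two isomorphisms at finite distance induce the same map on these blocks, and hence on vertices. This proves uniqueness.

We have also proved the forward direction of assertion 1. For the converse, choose bijections between corresponding vertex groups that fix the identity, and apply them syllable by syllable to reduced words. This gives an isomorphism $X\to X'$.

A finitely generated group quasi-isometric to $G$ quasi-acts properly and coboundedly on $X$, with uniform constants. Replace each quasi-isometry by the nearby automorphism. Uniqueness makes this an action, and the uniform bound makes it proper and cocompact. This proves assertion 2.

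For $G=W_\Gamma$, a label-preserving automorphism of $X$ is a left multiplication. Since $\sigma_x$ is constant, $\mathrm{Aut}(X)=W_\Gamma\rtimes\mathrm{Aut}(\Gamma)$. This proves assertion 3. ∎

## 7. Tight graphs and the proof of Theorem A

Say that $\Gamma$ satisfies $(E_r)$ if, for every vertex $c$ and every set $U$ of at most $r$ other vertices, some non-neighbour of $c$ is adjacent to all of $U$.

**Lemma 7.1.** *Condition $(E_2)$ implies (T2), and implies $e^{\perp\perp}=e$ for every non-edge $e$. If $(E_4)$ holds and every $e^\perp$ is irreducible, then $\Gamma$ is tight.*

*Proof.* Taking $U=e$ gives $e^{\perp\perp}=e$. Given $v\ne w$, choose a non-neighbour $u$ of $w$ adjacent to $v$. Then choose a non-neighbour $u'$ of $u$ adjacent to $v$ and $w$. The non-edge $\{u,u'\}$ verifies (T2).

Now assume the stronger hypotheses. If $e^\perp$ were a non-edge $\{u,w\}$, applying $(E_3)$ to $u$ and $e\cup\{w\}$ would give a third vertex of $e^\perp$. So (T1) holds.

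Let $\mathcal A,\mathcal A'$ be saturated, with members $e,e'$ and witnesses $c,c'$. Choose a non-neighbour $u$ of $c$ adjacent to all of $(e\cup\{c'\})\setminus\{c\}$. Choose a non-neighbour $w$ of $u$ adjacent to all of $e\cup\{c'\}$. Then $f=\{u,w\}\in\mathcal A$ and $c'\notin f$.

Next choose a non-neighbour $u'$ of $c'$ and a non-neighbour $w'$ of $u'$, both adjacent to all of $e'\cup f$. Then $\{u',w'\}\in\mathcal A'$ is orthogonal to $f$. This proves (T3). ∎

**Proposition 7.2.** *In the range of Theorem A, the graph $\Gamma$ is tight with probability tending to one.*

*Proof.* Take $C$ to be a sufficiently large absolute constant, assume $\varepsilon<1/2$, and put $q=1-p$. Passing to subsequences, it suffices to treat three ranges:

- (I) $p\le1/100$;
- (II) $p\ge1/100$ and $nq\ge C\log n$;
- (III) $(1+\varepsilon)\log n\le nq\le C\log n$.

Each assertion about $\Gamma$ below holds with probability tending to one.

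**Ranges I and II.** Here $np^2q$ is at least a large multiple of $\log n$. A union bound gives $(E_2)$. Chernoff's inequality gives $|e^\perp|\ge np^2/2$ for every $e$.

Conditionally on $e^\perp$, of size $s$, the complement of the graph induced on it is a random graph with edge probability $q$. It is disconnected with probability at most
$$\sum_{j\ge1}(ne^{-qs/2})^j=o(n^{-2}).$$
So (T1) and (T2) hold. In range II, condition $(E_4)$ fails with probability at most $n^5(1-qp^4)^{n-5}=o(1)$, and Lemma 7.1 finishes this case.

**Condition (T3) in range I.** Put $\mu=np$ and $k=np^2\ge C^2\log n$. Chernoff's inequality and union bounds give the following.

(i) Every degree is at most $1.01\mu$. Any two vertices have at least $0.99k$ common neighbours, and any three have at most $0.02k$.

(ii) If $B,D$ are disjoint nonempty sets with $|D|\le\min(|B|,0.7\mu)$, then fewer than $0.9k|B|$ edges join them.

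(iii) Every nonempty set $Z$ with $|Z|\le n/2$ spans fewer than $0.35\mu|Z|$ edges.

For (ii), put $s=|B|$. The mean is at most $0.7ks$, the failure probability is $e^{-\Omega(ks)}$, and there are at most $(n+1)^{2s}$ choices of the sets. For (iii), put $s=|Z|$. The mean is at most $\mu s/4$, the failure probability is $e^{-\Omega(\mu s)}$, and there are at most $n^s$ choices.

Let $\mathcal A$ be saturated. For an edge $ac$ of $\Gamma$, define the disjoint sets
$$B=\{b\in\mathrm{lk}(c):\{a,b\}\in\mathcal A\},\qquad D=\{d\in\mathrm{lk}(a):\{c,d\}\in\mathcal A\}.$$
Suppose $b\in B$, and let $c_0$ be a witness for $\{a,b\}$. Every vertex of $\{a,b\}^\perp$ outside $\mathrm{st}(c)\cup\mathrm{lk}(c_0)$ belongs to $D$. By (i), $b$ has at least $0.95k-1\ge0.9k$ neighbours in $D$. The symmetric statement holds for vertices of $D$.

By (ii), either $B,D$ are both empty, or both have more than $0.7\mu$ vertices. In the second case call the edge $ac$ *heavy*.

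Heavy edges exist because $\mathcal A$ is nonempty. If $ac$ is heavy, so is $bc$ for every $b\in B$. Thus every endpoint of a heavy edge lies on more than $0.7\mu$ heavy edges. By (iii), more than $n/2$ vertices are such endpoints.

Given two saturated families, some vertex is therefore an endpoint of heavy edges for both. Since its degree is at most $1.01\mu$, some edge $ac$ is heavy for both. For the same reason, the two corresponding sets $B$ intersect. So the families share a member, which proves (T3).

**Range III.** The complement graph $\Gamma^c$ has maximum degree $O(\log n)$, and its minimum degree exceeds any fixed constant. No two vertices have three common neighbours in $\Gamma^c$, since $n^5q^6\to0$.

In $\Gamma^c$, the closed neighbourhoods of four vertices other than $c$ therefore contain at most twelve neighbours of $c$. This gives $(E_4)$.

Also, $s=|e^\perp|=n-O(\log n)$, and each vertex of $e^\perp$ has at most four $\Gamma^c$-neighbours outside $e^\perp$. So every component of $\Gamma^c[e^\perp]$ has at least $j_0=\lceil9/\varepsilon\rceil$ vertices. Conditionally on $e^\perp$, the probability of a component with size in $[j_0,s/2]$ is at most
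$$\sum_{j_0\le j\le s/2}\left(\frac{3s}{j}\exp(-q(s-j))\right)^j\le\sum_{j\ge j_0}n^{-\varepsilon j/3}=O(n^{-3}).$$
For the inequality, note that if $j\le\varepsilon n/4$ then $q(s-j)\ge(1+\varepsilon/2)\log n$. For larger $j$, we have $3s/j\le12/\varepsilon$ and $q(s-j)\ge\frac12\log n$.

A union bound shows that every $e^\perp$ is irreducible. Lemma 7.1 applies. ∎

*Proof of Theorem A.* A random graph has trivial automorphism group with probability tending to one whenever $n\min(p,1-p)-\log n\to\infty$ [W]. Combine this with Proposition 7.2 and Theorem B. ∎

**Examples 7.3.** Sufficiently large Paley graphs realize every adjacency pattern to any five vertices [BT]. They satisfy $(E_4)$, and any two vertices of $e^\perp$ have a common non-neighbour in $e^\perp$. So they are tight.

The Higman–Sims graph is triangle-free, with 100 vertices and degree 22. For a vertex $a$, the 77 sets $\{a,b\}^\perp$ with $b$ a non-neighbour of $a$ have six elements each, and pairwise share at most two. This gives (T1). For (T2), take $e=\{v,u\}$, where $u$ is a non-neighbour of both $v$ and $w$.

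If $\mathcal A$ is saturated and $e\in\mathcal A$, then at least 14 of the 15 pairs in $e^\perp$ belong to $\mathcal A$. Applying this twice shows that each vertex $a$ covered by $\mathcal A$ lies in at least $1+14\cdot3=43>77/2$ members. The family covers $a$, at least 43 non-neighbours of $a$, and at least ten neighbours of $a$. So two saturated families cover a common vertex, and then share a member. The graph is therefore tight.

**Remark 7.4 (sharpness).** Suppose $n^{-2}\ll1-p\le(1-\varepsilon)\log n/n$. With probability tending to one, some vertex $v$ has exactly one non-neighbour $w$.

If $w$ has another non-neighbour $u$, then $u\mapsto uv$ defines an automorphism of $W_\Gamma$. It changes the stable length of $uw$ from 2 to 3. Otherwise $W_\Gamma$ has an infinite dihedral direct factor, which can be stretched. In both cases some quasi-isometry is at infinite distance from every isometry, so Theorem A(1) fails.
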